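\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Aut{{\rm Aut}}
\def\Mon{{\rm Mon}}
\def\ind{{\rm ind\,}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Decompositions of iterates]{On decompositions of iterates of indecomposable and non-special rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all indecomposable rational functions $F$ for which some iterate $F^{\circ l}$ has a decomposition into indecomposable functions not equivalent to $F\circ\dots\circ F$. They are the members of a one-parameter family of quadratic functions and certain explicit Latt\`es maps of odd prime degree. This removes the assumption on critical values from a theorem of Pakovich. We also prove his conjecture that, for any non-special rational function $F$, all decompositions of iterates of $F$ come from decompositions of one iterate $F^{\circ N}$. The number $N$ depends only on the degree of $F$.
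\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\C(z)$ have degree $m\geq 2$. One calls $F$ {\it indecomposable} if it is not a composition of two rational functions of degree at least two. Two decompositions $F_r\circ\dots\circ F_1$ and $G_s\circ\dots\circ G_1$ of the same function into factors of degree at least two are {\it equivalent} if $r=s$ and
$$F_i=\alpha_i^{-1}\circ G_i\circ\alpha_{i-1},\qquad 1\leq i\leq r,$$
for some M\"obius transformations $\alpha_i$ with $\alpha_0=\alpha_r=id$. For indecomposable $F$, a decomposition of $F^{\circ l}$ into indecomposable functions is {\it non-trivial} if it is not equivalent to $F\circ\dots\circ F$.

Iterates of indecomposable polynomials have no non-trivial decompositions, by the theory of Ritt \cite{ritt}. Pakovich (\cite{ite}, Theorem 1.1) proved the same for rational functions of degree $m\geq 4$ that are {\it simple}, that is, have $2m-2$ critical values. In \cite{per}, he extended this to simple cubic functions other than Latt\`es maps, and to a Zariski open set of quadratic functions. On the other hand, he found non-trivial decompositions for the second iterates of $(z^2-1)/(z^2+1)$ and of Latt\`es maps induced by multiplication by $i\sqrt p$, where $p$ is a prime (\cite{ite}, Section 5).

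Our main result settles the question for all indecomposable functions.

\begin{theorem}\label{t1}
Let $F$ be an indecomposable rational function of degree $m\geq 2$. Then no iterate of $F$ has a non-trivial decomposition, unless $F$ is conjugate to one of the following functions:
\begin{enumerate}
\item[i)] $\lambda\,\dfrac{z^2-1}{z^2+1}$, where $\lambda\in\C^*$;
\item[ii)] a Latt\`es map $A$ of odd prime degree $m$ given by $A(\wp(z))=\wp(az+b)$, where $\wp$ is the Weierstrass function of a lattice $\Lambda$ and
$$a\Lambda\subset\Lambda,\qquad 2b\in\Lambda,\qquad a^2\Lambda=m\Lambda.$$
\end{enumerate}
For each of these functions, the second iterate has a non-trivial decomposition.
\end{theorem}

For $m\geq5$, the conditions in ii) force $a=\pm i\sqrt m$. There are no exceptions of composite degree, and none with more than four critical values. A simple function of degree $m\geq 4$ is indecomposable (\cite{ite}, Theorem 2.2) and has at least six critical values, so Theorem \ref{t1} contains the main theorem of \cite{ite}.

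As an application, we extend the description of semigroups in Theorem 1.2 of \cite{ite}. Let $C_\infty(F)$ be the semigroup of non-constant rational functions commuting with an iterate of $F$, and $\Aut_\infty(F)$ the group of its elements of degree one. Let $\mu_F$ be the measure of maximal entropy of $F$, and $E_0(F)$ the group of M\"obius transformations preserving it. Finally, let $E(F)$ consist of $E_0(F)$ and of all $G$ of degree at least two with $\mu_G=\mu_F$. As usual, $F$ is {\it special} if it is a Latt\`es map or is conjugate to $z^{\pm m}$ or to $\pm T_m$, where $T_m$ is the Chebyshev polynomial.

\begin{theorem}\label{t2}
Let $F$ be a non-special indecomposable rational function with at least three critical values. Then
$$E_0(F)=\Aut_\infty(F)\qquad\text{and}\qquad E(F)=C_\infty(F)=\langle\Aut_\infty(F),F\rangle.$$
\end{theorem}

For decomposable $F$, uniqueness of decompositions can fail already for $F$ itself. Zieve and M\"uller \cite{zm} showed, however, that all decompositions of iterates of a non-special polynomial come from one iterate. Pakovich \cite{tame} proved this for {\it tame} rational functions, those for which the diagonal is the only component of $F(x)=F(y)$ of genus at most one. He conjectured it for all non-special functions (see \cite{tame} and the end of \cite{ite}). We prove this conjecture, uniformly in each degree.

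\begin{theorem}\label{t3}
For every $m\geq2$ there exists $N=N(m)$ with the following property. If $F$ is a non-special rational function of degree $m$ and $F^{\circ d}=X\circ Y$, where $d\geq N$ and $X,Y\in\C(z)$, then
$$X=F^{\circ k_1}\circ X',\qquad Y=Y'\circ F^{\circ k_2},\qquad X'\circ Y'=F^{\circ N}$$
for some $X',Y'\in\C(z)$ and $k_1,k_2\geq0$.
\end{theorem}

The decompositions $z^{6^d}=z^{2^d}\circ z^{3^d}$ show that the restriction on $F$ cannot be dropped. In the proof, the role of tameness is taken over by the next statement. Here and below, genus means geometric genus.

\begin{theorem}\label{t4}
For every $m\geq2$ there exists $k=k(m)\geq 1$ with the following property. If $F$ is a non-special rational function of degree $m$ and $n\geq k$, then every irreducible component of the curve $F^{\circ n}(x)=F^{\circ n}(y)$ not contained in the curve $F^{\circ(n-1)}(x)=F^{\circ(n-1)}(y)$ has genus at least two.
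\end{theorem}

This is a geometric counterpart of the cancellation theorem of Bell, Matsuzawa, and Satriano \cite{bms} for points over a fixed number field. Our proofs do not give explicit values of $N(m)$ and $k(m)$.

The proof of Theorem \ref{t1} has three steps. First, we show that if some iterate has a non-trivial decomposition, then the second iterate has one. Second, such a decomposition turns out to be the equality case of an elementary inequality for multiplicities, and for $m\geq3$ this forces $F$ to be a Latt\`es map. Third, we examine Latt\`es maps and quadratic functions directly. Theorem \ref{t4} is deduced from Levin's theorem \cite{lev} on symmetries of Julia sets, and Theorem \ref{t3} then follows by the scheme used in \cite{tame} for tame functions.

Section 2 contains the proof of Theorem \ref{t1}, and Section 3 that of Theorem \ref{t2}. Theorems \ref{t3} and \ref{t4} are proved in Section 4.

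\section{Decompositions of iterates of indecomposable functions}

\subsection{Monodromy groups and reduction to the second iterate}
Set
$$K_n=\C(F^{\circ n}),\qquad n\geq0,$$
so that $K_0=\C(z)$. We call these fields {\it standard}. By the L\"uroth theorem, the fields between $K_n$ and $K_0$ are the fields $\C(Y)$ with $F^{\circ n}=X\circ Y$. Maximal chains of such fields correspond to equivalence classes of decompositions of $F^{\circ n}$ into indecomposable functions. Thus, for indecomposable $F$, the iterate $F^{\circ n}$ has a non-trivial decomposition exactly when some field between $K_n$ and $K_0$ is not standard.

Fix a point $z_0$ that is not a critical value of any iterate of $F$. The monodromy group $G_n=\Mon(F^{\circ n})$ acts transitively on $\Omega_n=(F^{\circ n})^{-1}\{z_0\}$, and the map $F:\Omega_n\to\Omega_{n-1}$ induces an epimorphism $G_n\to G_{n-1}$. The fields $\C(Y)$ above are in bijection with the imprimitivity systems of $G_n$. The blocks corresponding to $\C(Y)$ are the fibers of $Y$ in $\Omega_n$, and they have $\deg Y$ elements. A larger field gives a finer partition, and a compositum gives the common refinement.

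Blocks of the groups $G_n$ were studied for polynomials in \cite{jp}, and for general endomorphisms of projective spaces in \cite{zh}. The use of normal subgroups to control decompositions is also well established, see \cite{mp}, \cite{knr}.

\begin{lemma}\label{ker}
If $F$ is indecomposable and $n\geq1$, then the kernel $H_n$ of $G_n\to G_{n-1}$ is transitive on every fiber of $F:\Omega_n\to\Omega_{n-1}$.
\end{lemma}

\begin{proof}
The stabilizer in $G_n$ of a point $t\in\Omega_1$ has index $m$, and it induces on $(F^{\circ(n-1)})^{-1}\{t\}$ the monodromy group of $F^{\circ(n-1)}$. Hence $|G_n|\geq m|G_{n-1}|$, and $H_n\neq1$. As $H_n$ is normal, its orbits form an imprimitivity system. They have more than one element and lie in fibers of $F$. The corresponding field $L$ therefore satisfies $K_1\subseteq L\subsetneq K_0$, and $L=K_1$ because $F$ is indecomposable.
\end{proof}

\begin{theorem}\label{two}
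Let $F$ be an indecomposable rational function of degree $m\geq 2$ such that some iterate of $F$ has a non-trivial decomposition. Then there exist rational functions $X,Y$ such that
\begin{equation}\label{sq}
F\circ F=X\circ Y,\qquad \deg X=\deg Y=m,\qquad \C(F,Y)=\C(z).
\end{equation}
In particular, $F^{\circ2}$ has a non-trivial decomposition.
\end{theorem}

\begin{proof}
Let $n$ be the least number for which there is a non-standard field $L=\C(Y)$ between $K_n$ and $K_0$, and write $F^{\circ n}=X\circ Y$. Clearly, $n\geq2$.

We have $L\not\subseteq K_1$. Indeed, if $Y=Y'\circ F$, then $F^{\circ(n-1)}=X\circ Y'$, so $\C(Y')$ is standard, and then so is $L$. The compositum $LK_{n-1}$ is standard by the choice of $n$, and is not contained in $K_1$. Hence
\begin{equation}\label{comp}
\C(Y,F^{\circ(n-1)})=\C(z).
\end{equation}
Let $B\subseteq\Omega_n$ be a fiber of $Y$. By \eqref{comp}, the map $F^{\circ(n-1)}:\Omega_n\to\Omega_1$ is injective on $B$. Therefore $F$ is injective on $B$, and $2\leq|B|\leq m$.

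The set $F(B)$ is a block of $G_{n-1}$. To see this, suppose that $gF(B)$ meets $F(B)$ for some $g\in G_n$, so that $F(gx)=F(y)$ with $x,y\in B$. By Lemma \ref{ker}, $hgx=y$ for some $h\in H_n$. Then $hgB=B$, and applying $F$ we obtain $gF(B)=F(B)$.

By the choice of $n$, the block $F(B)$ is a fiber of some iterate $F^{\circ j}$. Since $m^j=|B|$, we have $j=1$ and $\deg Y=m$. Thus $F^{\circ2}$ is constant on $B$, while $F^{\circ(n-1)}$ is injective on $B$. It follows that $n=2$, and \eqref{comp} gives \eqref{sq}.
\end{proof}

\subsection{Ramification of solutions of $F\circ F=X\circ Y$}
We write $\deg_qA$ for the multiplicity of a rational function $A$ at $q$. The cycle lengths of the local monodromy of $A$ at a point $p$ are the numbers $\deg_qA$, $q\in A^{-1}\{p\}$. For a permutation $\sigma$, let $\ind\sigma$ be the sum of $d-1$ over all its cycles, where $d$ is the length of the cycle. By the Riemann--Hurwitz formula, the indices of the local monodromies of $A$ add up to $2\deg A-2$.

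The following statement is a form of Abhyankar's lemma.

\begin{lemma}\label{abh}
Let $A,B,C,D$ be non-constant rational functions with $A\circ B=C\circ D$, $\C(B,D)=\C(z)$, and $\deg B=\deg C$. Then the local monodromy of $B$ at any point $q$ has the cycle type of $\sigma^{e}$, where $\sigma$ is the local monodromy of $C$ at $A(q)$ and $e=\deg_qA$.
\end{lemma}

\begin{proof}
The map $(B,D)$ is injective outside a finite set. So for $t\neq q$ close to $q$, the function $D$ maps $B^{-1}\{t\}$ injectively, and hence bijectively, to $C^{-1}\{A(t)\}$. When $t$ turns once around $q$, the point $A(t)$ turns $e$ times around $A(q)$.
\end{proof}

\begin{lemma}\label{ar}
Let $d\geq2$, and let $e_1,\dots,e_s$ be positive integers with greatest common divisor one. Then
$$\sum_{i=1}^s\bigl(d-\gcd(d,e_i)\bigr)\geq d-1.$$
If equality holds, then one of the $e_i$ is coprime to $d$, and the others are divisible by $d$.
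\end{lemma}

\begin{proof}
A summand is zero if $d\mid e_i$, and is at least $d/2$ otherwise. Not all summands are zero. If at least two are non-zero, the sum is at least $d$. If only the $i$th is non-zero, then $\gcd(d,e_i)$ divides all of $e_1,\dots,e_s$ and so equals one.
\end{proof}

Recall that $F$ is a Latt\`es map if and only if there is a function $\nu:\C\P^1\to\mathbb N$, equal to one outside a finite set, such that
\begin{equation}\label{lat}
\nu(F(z))=\nu(z)\deg_zF,\qquad z\in\C\P^1.
\end{equation}
Such a function takes values at most six, and differs from one at no more than four points (see \cite{mil}, Section 4).

\begin{theorem}\label{ram}
Let $F$ be an indecomposable rational function of degree $m\geq3$ for which \eqref{sq} has a solution. Then $F$ is a Latt\`es map.
\end{theorem}

\begin{proof}
Let $V$ and $W$ be the sets of critical values of $F$ and $X$, and let $\tau_p$ and $\sigma_p$ be the local monodromies of $F$ and $X$ at $p$. Set $e_q=\deg_qF$. By Lemma \ref{abh},
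\begin{equation}\label{loc}
\tau_q\ \text{ has the cycle type of }\ \sigma_{F(q)}^{\,e_q},\qquad q\in\C\P^1.
\end{equation}
In particular, $F(V)\subseteq W$. We will repeatedly use the fact that the $e$th power of a $d$-cycle consists of $\gcd(d,e)$ cycles of length $d/\gcd(d,e)$.

\smallskip
{\it Step 1: $|V|\geq3$.} Suppose that $|V|=2$. If there were a point $p\in W\setminus V$, then by \eqref{loc} all the $m\geq3$ points of $F^{-1}\{p\}$ would lie in $V$. Hence $W\subseteq V$, and so $W=V$. Both $F$ and $X$ are then totally ramified over the two points of $V$. By \eqref{loc}, every $\tau_q$ is trivial, which is absurd.

\smallskip
{\it Step 2: the multiplicities of $F$ in any fiber have greatest common divisor one.} Suppose that a prime $\ell$ divides all cycle lengths of some $\tau_{q_1}$. Set $p=F(q_1)$, and let $\ell^j$ be the largest power of $\ell$ dividing all cycle lengths of $\sigma_p$. Then $\ell^j\mid m$. By \eqref{loc}, for $q\in F^{-1}\{p\}$ all cycle lengths of $\tau_q$ are divisible by $\ell$ if and only if $\ell^j\nmid e_q$. Thus $\ell^j\nmid e_{q_1}$. Since the numbers $e_q$, $q\in F^{-1}\{p\}$, add up to $m$, this fiber contains a second point $q_2$ with $\ell^j\nmid e_{q_2}$.

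Let $\alpha$ be a M\"obius transformation sending $q_1,q_2$ to $0,\infty$. The orders of all zeros and poles of $\alpha\circ F$ are divisible by $\ell$, so $\alpha\circ F=z^\ell\circ R$ with $R\in\C(z)$. As $F$ is indecomposable, $\deg R=1$. This contradicts Step 1.

\smallskip
{\it Step 3: comparison of the Riemann--Hurwitz formulas for $F$ and $X$.} Let $d$ run over the cycle lengths of $\sigma_p$, with repetitions. By \eqref{loc}, Step 2, and Lemma \ref{ar},
\begin{align*}
2m-2=\sum_q\ind\tau_q&=\sum_{p\in W}\ \sum_{d}\ \sum_{q\in F^{-1}\{p\}}\bigl(d-\gcd(d,e_q)\bigr)\\
&\geq\sum_{p\in W}\ \sum_d\,(d-1)=\sum_{p\in W}\ind\sigma_p=2m-2.
\end{align*}
So equality holds in each application of Lemma \ref{ar}, and we obtain:
\begin{itemize}
\item[$(*)$] for every $p\in W$ and every cycle length $d\geq2$ of $\sigma_p$, one of the numbers $e_q$, $q\in F^{-1}\{p\}$, is coprime to $d$, and the others are divisible by $d$.
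\end{itemize}
In particular, for $p\in W$ the permutation $\tau_p$ has at most one fixed point, whence $W\subseteq V$. Moreover, the point $q$ with $e_q$ coprime to $d$ lies in $V$ by \eqref{loc}. Hence $F(V)=W$.

\smallskip
{\it Step 4: $V=W$, and $F$ permutes $V$.} Apply Lemma \ref{abh} to $X\circ Y=F\circ F$. It shows that, for $p\in V\setminus W$, all the $m$ points of $X^{-1}\{p\}$ are critical values of $Y$. Since $Y$ has at most $2m-2$ critical values, $|V\setminus W|\leq1$.

Suppose that distinct points $q,q'\in V$ have the same image $p$ under $F$. As $\tau_{q'}$ is non-trivial, some cycle length $d\geq2$ of $\sigma_p$ does not divide $e_{q'}$. By $(*)$, $d$ divides $e_q$. Therefore $\tau_q$ has at least two fixed points, and $q\notin W$ by Step 3. In the same way $q'\notin W$, contradicting $|V\setminus W|\leq1$. Thus $F:V\to W$ is a bijection, and the inclusion $W\subseteq V$ is an equality.

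\smallskip
{\it Step 5: verification of \eqref{lat}.} Let $\nu(z)$ be the order of $\tau_z$, that is, the least common multiple of the multiplicities of $F$ over $z$. Take $q\in V$ and set $p=F(q)$. Since $q$ is the only point of $V$ over $p$, it is the distinguished point in $(*)$ for every $d$. Hence $e_q$ is coprime to the order of $\sigma_p$, this order equals $\nu(q)$ by \eqref{loc}, and it divides $e_{q'}$ for every other point $q'\in F^{-1}\{p\}$. At least one such $q'$ exists, by Step 2. Consequently,
$$e_q\,\nu(q)\mid\nu(F(q)),\qquad q\in V.$$
Multiplying over $q\in V$ and using Step 4, we find that $e_q=1$ and $\nu(F(q))=\nu(q)$. So \eqref{lat} holds on $V$.

For $q'$ as above, $\nu(p)=\nu(q)$ divides $e_{q'}$, which in turn divides $\nu(p)$. Since $\nu(q')=1$, equality \eqref{lat} holds at $q'$. Finally, if $F(z)\notin V$, then $z\notin V$ and both sides of \eqref{lat} equal one.
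\end{proof}

\subsection{Latt\`es maps and quadratic functions}

\begin{theorem}\label{lattes}
Let $F$ be an indecomposable Latt\`es map of degree $m\geq3$. Then $F^{\circ2}$ has a non-trivial decomposition if and only if $F$ is conjugate to a function from part {\rm ii)} of Theorem \ref{t1}.
\end{theorem}

\begin{proof}
By \cite{mil}, Theorem 3.1, there exist a torus $T=\C/\Lambda$, a cyclic group $U$ of rotations of $T$ about the origin of order $2,3,4$, or $6$, and an affine self-map $\psi(z)=az+b$ of $T$ commuting with $U$, such that
$$F\circ\theta=\theta\circ\psi,$$
where $\theta:T\to T/U\cong\C\P^1$ is the quotient map.

Let $\Gamma_n=a^{-n}\Lambda/\Lambda$, viewed as a group of $m^n$ translations of $T$. The function $F^{\circ n}\circ\theta=\theta\circ\psi^{\circ n}$ is invariant under $\Gamma_n\rtimes U$, and its degree is the order of this group. So it is a Galois covering with group $\Gamma_n\rtimes U$. The fields between $K_n$ and $K_0$ therefore correspond to the subgroups of $\Gamma_n\rtimes U$ containing $U$, that is, to the $U$-invariant subgroups of $\Gamma_n$.

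If $|U|>2$, then the subring $R$ of $\C$ generated by $U$ is the ring of Gaussian or Eisenstein integers, a principal ideal domain. The lattice $\Lambda$ is a free $R$-module of rank one, so $a\in R$ and $\Gamma_n\cong R/(a^n)$. Since $F$ is indecomposable, $a$ is a prime of $R$. Hence $\Gamma_2$ has exactly three submodules, and all fields between $K_2$ and $K_0$ are standard.

If $|U|=2$, then $2b\in\Lambda$, and after conjugating $F$ we have $\theta=\wp$. All subgroups of $\Gamma_n$ are $U$-invariant, so indecomposability means that $m$ is prime. The group $\Gamma_2$ of order $m^2$ has a subgroup other than $0,\Gamma_1,\Gamma_2$ if and only if it is not cyclic. This happens exactly when $\Gamma_2=m^{-1}\Lambda/\Lambda$, that is, when $a^2\Lambda=m\Lambda$.
\end{proof}

Notice that if $a^2\Lambda=m\Lambda$, then $u=a^2/m$ is an automorphism of $\Lambda$, and the integer $a+\bar a$ satisfies
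$$(a+\bar a)^2=m(2+u+\bar u)\in\{0,m,2m,3m,4m\}.$$
For a prime $m\geq5$ this gives $a+\bar a=0$, so $a=\pm i\sqrt m$.

\begin{proof}[Proof of Theorem \ref{t1}]
For $m\geq3$, combine Theorems \ref{two}, \ref{ram}, and \ref{lattes}.

Let $m=2$, and suppose that an iterate of $F$ has a non-trivial decomposition. By Theorem \ref{two} and Lemma \ref{abh}, relation \eqref{loc} holds. Let $v_1,v_2$ be the critical values of $F$. Since $\tau_{v_1}$ is non-trivial, $\sigma_{F(v_1)}$ is a transposition and $e_{v_1}=1$. By \eqref{loc}, the second preimage of $F(v_1)$ is also a critical value. Thus $F(v_1)=F(v_2)$.

Conjugating, we may assume that the critical points of $F$ are $0$ and $\infty$, so that $F=\alpha(z^2)$ for a M\"obius transformation $\alpha$. The critical values $\alpha(0)$ and $\alpha(\infty)$ are distinct and have equal squares. Hence $F=\lambda(z^2-c)/(z^2+c)$ with $\lambda,c\in\C^*$, and a conjugation by a scaling makes $c=1$.

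Conversely, a function from part i) is even and satisfies $F(1/z)=-F(z)$. So $F^{\circ2}$ is invariant under $z\mapsto1/z$, and $\C(z+1/z)$ is a non-standard field between $K_2$ and $K_0$.
\end{proof}

\section{Groups and semigroups related to indecomposable functions}

We use three known facts, collected in \cite{ite}, Section 3.1. The set $E(F)$ is a semigroup. It contains $C_\infty(F)$. Finally, by results of Levin, Przytycki, and Ye (\cite{lev}, \cite{lp}, \cite{ye}), if $F$ is non-special, then every $G\in E(F)$ of degree at least two satisfies
\begin{equation}\label{lpy}
F^{\circ k_1}=F^{\circ k_2}\circ G^{\circ l}
\end{equation}
for some $k_1,l\geq1$ and $k_2\geq0$. The argument below adapts that of \cite{ite}.

\begin{proof}[Proof of Theorem \ref{t2}]
The function $F$ is not among the exceptions of Theorem \ref{t1}. Let $G\in E(F)$ have degree at least two. By \eqref{lpy}, the field $\C(G)$ contains $K_{k_1}$, so it is standard. Thus $G=\alpha\circ F^{\circ s}$ for a M\"obius transformation $\alpha$. Since $\mu_F$ is invariant under both $F$ and $G$, we have $\alpha\in E_0(F)$. Hence $E(F)=\langle E_0(F),F\rangle$.

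Taking $G=F\circ\beta$ with $\beta\in E_0(F)$, we obtain an endomorphism $\gamma$ of $E_0(F)$ such that $F\circ\beta=\gamma(\beta)\circ F$. This equality shows that $E_0(F)$ permutes the critical points of $F$. There are at least three of them, so $E_0(F)$ is finite.

If $\ker\gamma$ contained some $\beta\neq id$, then $F$ would factor through the quotient map by the cyclic group $\langle\beta\rangle$. Being indecomposable, $F$ would have only two critical values. So $\gamma$ is an automorphism, and $\gamma^{\circ r}=id$ for some $r\geq1$. Every element of $E_0(F)$ therefore commutes with $F^{\circ r}$, and
$$E(F)\subseteq\langle\Aut_\infty(F),F\rangle\subseteq C_\infty(F)\subseteq E(F).$$
Comparing elements of degree one gives $E_0(F)=\Aut_\infty(F)$.
\end{proof}

\section{Decompositions of iterates of non-special functions}

\subsection{Components of small genus of $F^{\circ n}(x)=F^{\circ n}(y)$}
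In this section $F$ may be decomposable. The measure $\mu=\mu_F$ is a probability measure without atoms, and its support is the Julia set $J$. It satisfies $F^*\mu=m\mu$ and has continuous local potentials (see \cite{lyu}, \cite{sib}). For a non-constant holomorphic map $\varphi$, the value of $\varphi^*\mu$ on a set $S$ is the integral with respect to $\mu$ of the number of preimages in $S$.

We need the following case of Theorem 1 of \cite{lev} (see also \cite{dfg}, Theorem 2.1).

\begin{theorem}[Levin]\label{levin}
Let $D$ be an open disk centered at a point of $J$. Suppose that there is an infinite normal family of holomorphic maps $\varphi:D\to\C\P^1$, without constant limit functions, such that $\varphi^{-1}(J)=J\cap D$ and $\varphi^*\mu=\mu|_D$. Then $F$ is special.
\end{theorem}

Dujardin, Favre, and Gauthier (\cite{dfg}, Lemma 2.3) showed that the conditions on normality and on limit functions follow from the condition on the measure. We include the argument in the case we need.

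\begin{lemma}\label{fin}
Let $F$ be non-special, and let $D$ be an open disk centered at a point of $J$ with $\mu(D)<1$. Then only finitely many holomorphic maps $\varphi:D\to\C\P^1$ satisfy $F^{\circ n}\circ\varphi=F^{\circ n}$ for some $n\geq1$.
\end{lemma}

\begin{proof}
Any such $\varphi$ is non-constant. It satisfies $\varphi^{-1}(J)=J\cap D$ because $J$ is completely invariant, and $\varphi^*\mu=\mu|_D$ because $F^*\mu=m\mu$. In particular, $\mu(\varphi(D))\leq\mu(D)$.

Choose $\varepsilon>0$ so that every spherical disk of radius $\varepsilon$ has measure less than $(1-\mu(D))/2$. The complement of $\varphi(D)$ cannot be covered by two such disks, so $\varphi$ omits three points at mutual distances at least $\varepsilon$. By Montel's theorem, the maps $\varphi$ form a normal family.

Suppose that a sequence $\varphi_j$ of these maps converges locally uniformly to a constant $w$, and let $u$ be a continuous potential of $\mu$ near $w$. On a smaller disk concentric with $D$, the functions $u\circ\varphi_j$ with $j$ large are potentials of $\mu$, and they converge uniformly to a constant. Hence $\mu$ vanishes on this disk, which is impossible as its center lies in $J$. Now apply Theorem \ref{levin}.
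\end{proof}

\begin{theorem}\label{curves}
If $F$ is non-special, then the curves $F^{\circ n}(x)=F^{\circ n}(y)$, $n\geq1$, have altogether only finitely many irreducible components of genus at most one.
\end{theorem}

\begin{proof}
Fix five disjoint open disks $D_1,\dots,D_5$ centered at points of $J$. Each has positive measure, and hence measure less than one. Let $C$ be a component of genus $g\leq1$, and let $\pi_1,\pi_2$ be the coordinate functions on its normalization. They are non-constant. If $d=\deg\pi_1$, then
$$\sum_z(\deg_z\pi_1-1)=2d+2g-2\leq2d.$$

A connected component of $\pi_1^{-1}(D_i)$ of degree $\delta$ over $D_i$ has Euler characteristic at most one, so it contributes at least $\delta-1$ to this sum. For $\delta\geq2$ this is at least $\delta/2$. If all components over all five disks had degree at least two, the sum would be at least $5d/2$. Hence $\pi_1$ has a holomorphic section $s$ over some $D_i$.

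The map $\varphi=\pi_2\circ s$ satisfies $F^{\circ n}\circ\varphi=F^{\circ n}$ on $D_i$ for some $n$, and $C$ is the Zariski closure of its graph. By Lemma \ref{fin}, there are only finitely many possibilities for $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Say that an irreducible curve has {\it level} $n$ if it lies in the curve $F^{\circ n}(x)=F^{\circ n}(y)$ but not in $F^{\circ(n-1)}(x)=F^{\circ(n-1)}(y)$. In the variety ${\rm Rat}_m$ of rational functions of degree $m$, let $Z_n$, $n\geq 1$, be the set of non-special functions having a curve of level $n$ and genus at most one.

The map $(F,F)$ sends a curve of level $n+1$ onto a curve of level $n$, and does not increase the genus. Thus $Z_{n+1}\subseteq Z_n$, and it suffices to show that some $Z_k$ is empty. By Theorem \ref{curves}, $\bigcap_nZ_n=\emptyset$.

Each $Z_n$ is constructible. Indeed, among curves of a given bidegree in $(\C\P^1)^2$, the irreducible ones of genus at most one form a constructible set, since a family of curves can be normalized simultaneously after stratifying its base. A curve of level $n$ has bidegree at most $(m^n,m^n)$, and having level $n$ is a constructible condition on the pair formed by the curve and $F$. The special functions form a constructible set as well: apart from finitely many conjugacy classes, they are defined by the existence of at most four points, with weights at most six, for which \eqref{lat} holds. The claim now follows from Chevalley's theorem.

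The Zariski closures of the sets $Z_n$ decrease, so for large $n$ they equal one closed set $Z$. Suppose that $Z\neq\emptyset$, and let $Z'$ be an irreducible component of $Z$. Then every $Z_n$ contains a non-empty Zariski open subset of $Z'$. By the Baire theorem these subsets have a common point, contrary to $\bigcap_nZ_n=\emptyset$.
\end{proof}

\subsection{Left factors of iterates}
The next statement replaces the bound obtained for tame functions in Section 3 of \cite{tame}.

\begin{theorem}\label{left}
Let $F$ be a non-special rational function of degree $m$, and $k=k(m)$ the number from Theorem \ref{t4}. Suppose that $F^{\circ n}=X\circ Y$, where $n\geq1$ and $F^{\circ(n-1)}\notin\C(Y)$. Then $\deg X\leq m^{4k}$.
\end{theorem}

\begin{proof}
We may assume that $n\geq k$. Set
$$L=\C(Y),\qquad u=F^{\circ(n-k)}(z),\qquad t=F^{\circ n}(z).$$
Then $F^{\circ k}(u)=t\in L$, while $F^{\circ(k-1)}(u)\notin L$. So some automorphism of an algebraic closure of $\C(z)$ fixes $L$ pointwise and moves $F^{\circ(k-1)}(u)$. The image $v$ of $u$ under this automorphism satisfies
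$$F^{\circ k}(v)=F^{\circ k}(u)=t,\qquad F^{\circ(k-1)}(v)\neq F^{\circ(k-1)}(u).$$
Thus $\C(u,v)$ is the function field of a curve of level $k$, and has genus at least two.

The field $L(u)\subseteq\C(z)$ is rational by the L\"uroth theorem, and so is the isomorphic field $L(v)$. Their compositum $M=L(u,v)$ has degree at most $m^k$ over each of them. By Riemann's inequality (\cite{sti}, Corollary 3.11.4), $g(M)\leq(m^k-1)^2$. The Riemann--Hurwitz formula now gives
$$[M:\C(u,v)]\leq g(M)-1\leq m^{2k}.$$
Since also $[\C(u,v):\C(t)]\leq m^{2k}$, we conclude that
$\deg X=[L:\C(t)]\leq[M:\C(t)]\leq m^{4k}$.
\end{proof}

Left factors of bounded degree are covered by the following result (\cite{ic}; it is restated at the beginning of Section 4 of \cite{tame}).

\begin{theorem}[Pakovich]\label{pak}
There is a function $\Phi:\mathbb N\times\mathbb N\to\mathbb N$ with the following property. If $F,X,Y$ are rational functions with $\deg F\geq2$ and $F^{\circ n}=X\circ Y$, then $Y$ is a rational function of $F^{\circ(n-j)}$ for some $j$ with $0\leq j\leq\min\{n,\Phi(\deg F,\deg X)\}$.
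\end{theorem}

\begin{proof}[Proof of Theorem \ref{t3}]
Set $N=\max\{\Phi(m,i):1\leq i\leq m^{4k}\}$, where $k=k(m)$. Let $F^{\circ d}=X\circ Y$ with $d\geq N$, and let $n\leq d$ be the least non-negative integer such that $F^{\circ n}\in\C(Y)$.

If $n\leq N$, then $F^{\circ N}=X'\circ Y$ for some $X'\in\C(z)$. Cancelling $Y$ on the right, we get $X=F^{\circ(d-N)}\circ X'$, and we take $Y'=Y$.

If $n>N$, write $F^{\circ n}=X'\circ Y$, so that $X=F^{\circ(d-n)}\circ X'$. By Theorem \ref{left}, $\deg X'\leq m^{4k}$. By Theorem \ref{pak}, $Y=Y'\circ F^{\circ(n-N)}$ for some $Y'\in\C(z)$. Cancelling $F^{\circ(n-N)}$ on the right gives $X'\circ Y'=F^{\circ N}$.
\end{proof}

\end{document}
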